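\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\vol}{vol}

\title[Simplicial volumes of fiber bundles]{On the lower bound for the
simplicial volume of a fiber bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simplicial volume of a fiber bundle is at least the
product of those of fiber and base if the base is hyperbolic or has
dimension at most $3$. For all fiber dimensions $\geq 3$ and base
dimensions $\geq 4$ we construct counterexamples to this inequality.
\end{abstract}

\maketitle

Gromov's simplicial volume $\|M\|$ of a closed oriented manifold $M$ is the
$\ell^1$-seminorm of its real fundamental class. One of its basic
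properties~\cite{gromov} is that a product $X=F\times B$ satisfies
\begin{equation}\label{l}
\|X\|\geq\|F\|\cdot\|B\| \ .
\end{equation}
Prompted by A.~Landman, Hoster and Kotschick~\cite{HK} asked whether this
remains true when $X$ is the total space of a bundle with fiber $F$ and base
$B$. They proved it when $F$ is a surface, and hence whenever $\dim X\leq 4$.
Bucher~\cite{bucher} then improved the constant for surface fibers. If the base
is a surface too, her constant is $\frac32$, which is optimal~\cite{BK}. For
fibers of higher dimension, the positivity results known to us need special
hypotheses, such as negative curvature of the fiber~\cite{meng}; see
also~\cite{LMR}.

We determine exactly in which dimensions~\eqref{l} holds:

\begin{thm}\label{t:main}
Let $n,p\geq 1$. If $n\leq 2$ or $p\leq 3$, then~\eqref{l} holds for every
oriented bundle of closed connected manifolds with $\dim F=n$ and $\dim B=p$.
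If $n\geq 3$ and $p\geq 4$, then there is a smooth bundle in these dimensions
with $\|F\|>0$, $\|B\|>0$ and $\|X\|=0$.
\end{thm}

The case $n\leq 2$ is due to Hoster and Kotschick. The other cases are
Theorems~\ref{t:base} and~\ref{t:counter} below. We also prove~\eqref{l} for
all hyperbolic bases, and for all prime $3$-dimensional fibers
(Theorem~\ref{t:fiber}). Over a surface we obtain, for arbitrary fibers,
constants which grow from $\frac32$ to $\frac{\pi^2}{4}$ and improve on
Bucher's even for products (Theorem~\ref{t:surface}).

Throughout, $F$, $B$ and $M$ are closed connected oriented manifolds,
$\pi\colon X\to B$ is an oriented locally trivial bundle with fiber $F$, and
$n=\dim F$, $p=\dim B$. Homology has real coefficients. We use the following
facts, for which see~\cite{gromov,frigerio}.
\begin{itemize}
\item[(i)] The seminorm $\|\xi\|$ of a homology class is the maximum of
$\langle a,\xi\rangle$ over all cocycles $a$ with $\|a\|_\infty\leq 1$. It is
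attained by an alternating cocycle.
\item[(ii)] A map of connected spaces which is surjective on $\pi_1$, with
amenable kernel, preserves the seminorms of homology classes.
\item[(iii)] Classes of degree one have seminorm zero, and
$\|\xi\times\eta\|\leq\binom{i+j}{i}\|\xi\|\cdot\|\eta\|$ for classes of
degrees $i$ and $j$. In dimensions $\geq 3$ the simplicial volume is additive
under connected sums.
\item[(iv)] Let $v_p$ be the maximal volume of a geodesic simplex, possibly
with ideal vertices, in $\Hy^p$. If $M$ is hyperbolic of dimension $p$, then
$v_p\|M\|=\vol(M)$. If $M$ is any $3$-manifold, then $v_3\|M\|$ is the total
volume of the hyperbolic pieces in its prime and JSJ decompositions. This last
statement uses~\cite{soma} and geometrization, cf.~\cite{AFW}.
\end{itemize}

We begin with a pointwise form of the Gromov--Thurston volume count. The way
we combine the pieces of a $3$-manifold follows the treatment of graphs of
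groups in~\cite{BBFIPP}.

Let $M$ be hyperbolic of dimension $p\geq 2$, or arbitrary of dimension $p=3$,
and let $\Gamma=\pi_1(M)$. Cut $M$ along the spheres and tori of its prime and
JSJ decompositions; a hyperbolic $M$ is left uncut. We call the lifts of these
surfaces to the universal covering $\tilde M$ \emph{walls}, and the components
of their complement which lie over hyperbolic pieces \emph{chambers}. The
stabilizer $\Gamma_C$ of a chamber $C$ acts as a lattice on a copy $H_C$ of
$\Hy^p$. We identify $C$, equivariantly and preserving orientations, with $H_C$
minus a discrete set of punctures, one for each spherical wall of $C$. On a
collar of a planar wall we take this identification to be
$(x,t)\mapsto(x,1/t)$ in upper half-space coordinates.

Every wall separates $\tilde M$, so each component of $\tilde M\setminus C$
contains exactly one wall of $C$. Collapsing it to the corresponding puncture
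or parabolic fixed point gives a continuous map
$$
\phi_C\colon\tilde M\longrightarrow H_C\cup\partial H_C \ .
$$
We make all choices downstairs in $M$. Then $\Gamma$ acts freely on the
disjoint union $H$ of the $H_C$, compatibly with the $\phi_C$, and
$\vol(H/\Gamma)=v_p\|M\|$ by~(iv).

For a singular $p$-simplex $\tau$ in $\tilde M$ define
$\chi_\tau\colon H\to\{0,\pm1\}$ as follows. On $H_C$ it is the characteristic
function of the geodesic simplex spanned by the $\phi_C$-images of the vertices
of $\tau$, multiplied by the sign of its orientation. It is zero on $H_C$ if
this simplex is degenerate. Note that $\chi_{g\tau}=\chi_\tau\circ g^{-1}$.

\begin{lem}\label{l:count}
{\rm (a)} The function $\chi_\tau$ is non-zero on at most one $H_C$. In
particular $\int_H|\chi_\tau|\leq v_p$.

{\rm (b)} Let $w=\sum_{i=1}^m\sum_{g\in\Gamma}f_i(g)\,g\tau_i$ be a locally
finite cycle representing the fundamental class of $\tilde M$. Then for almost
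all $y\in H$ the sum $\sum_{i,g}f_i(g)\chi_{g\tau_i}(y)$ is finite and equal
to $1$.
\end{lem}
\begin{proof}
For chambers $C\neq C'$, the component of $\tilde M\setminus C$ containing $C'$
and the component of $\tilde M\setminus C'$ containing $C$ together cover
$\tilde M$. One of them contains two vertices of $\tau$, and these are
identified by $\phi_C$ or by $\phi_{C'}$. This proves~(a).

For~(b), regard $H_C\cup\partial H_C$ as the Klein ball in $\R^p$. Suppose that
$y\in H_C$ is not a puncture, and is not in the convex hull of any $p$ of the
countably many images of vertices of $w$.

We claim that $y$ lies in the convex hull of $\phi_C(g\tau_i)$ for only
finitely many $(i,g)$. If $g\tau_i$ misses $C$, its image is a single point
different from $y$. The remaining $g\tau_i$ form finitely many
$\Gamma_C$-orbits, because each $\tau_i$ meets only finitely many chambers. By
our choice of collars, the image of each of them is contained in a polytope
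with finitely many vertices, all of which are in $H_C$ or are parabolic fixed
points. The orbit $\Gamma_Cy$ is discrete and avoids a horoball at every
parabolic fixed point, so it meets such a polytope in a finite set. This proves
the claim.

Let $w'$ be the part of $w$ formed by these finitely many terms. As
$\partial w'=-\partial(w-w')$, the simplices of $\partial w'$ have images whose
convex hulls miss $y$. The point $y$ has a single preimage under $\phi_C$, near
which $\phi_C$ is an orientation-preserving homeomorphism. Hence
$(\phi_C)_*w'$ represents the generator of $H_p(\R^p,\R^p\setminus y)$. The
linear homotopy from a singular simplex to the affine simplex with the same
vertices stays in the convex hull of the former. So the affine straightening of
$(\phi_C)_*w'$ also represents the generator. In it, the simplex coming from
$g\tau_i$ contributes $\chi_{g\tau_i}(y)$, and~(b) follows.
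\end{proof}

Hoster and Kotschick use a bounded class on $X$ which is non-zero on the fiber.
In general there is no such class, as Theorem~\ref{t:counter} shows. We use
instead a class defined only on a covering of $X$. The price is that we obtain
a cycle on $\tilde B$ which is not invariant but merely has bounded
coefficients, like those of Block and Weinberger~\cite{BW}.

\begin{thm}\label{t:base}
If $B$ is hyperbolic, or if $\dim B\leq 3$, then
$\|X\|\geq\|F\|\cdot\|B\|$ for every fiber $F$.
\end{thm}
\begin{proof}
We may assume that $\|F\|$ and $\|B\|$ are positive. Then
Lemma~\ref{l:count} applies to $M=B$. Let $\Gamma=\pi_1(B)$, and let
$\hat\pi\colon\hat X\to\tilde B$ be the pulled back bundle, so that
$X=\hat X/\Gamma$. The map $\pi_1(F)\to\pi_1(\hat X)$ is surjective, and its
kernel is a quotient of $\pi_2(B)$, hence abelian. By~(i) and~(ii) there is an
$n$-cocycle $a$ on $\hat X$ with $\|a\|_\infty\leq 1$ and
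$\langle a,[F]\rangle=\|F\|$.

Let $z=\sum_i\lambda_i\sigma_i$ be a fundamental cycle of $X$. Choose lifts
$\hat\sigma_i$, and let $\hat z=\sum_{i,g}\lambda_i\,g\hat\sigma_i$ be the
lifted locally finite fundamental cycle of $\hat X$. Let $\rho_i$ be the front
$n$-face of $\hat\sigma_i$, and $\tau_i$ the projection to $\tilde B$ of its
back $p$-face. Since $\hat\pi$ is proper,
$$
w=\hat\pi_*(a\cap\hat z)=\sum_{i,g}\lambda_i\,a(g\rho_i)\,g\tau_i
$$
is a locally finite cycle. If $u$ is a cocycle representing the generator of
$H^p(\tilde B,\tilde B\setminus\text{point})$, then $\hat\pi^*u$ is
Poincar\'e dual to a fiber, and so
$$
\langle u,w\rangle=\langle a\cup\hat\pi^*u,\hat z\rangle
=\pm\langle a,[F]\rangle=\pm\|F\| \ .
$$
Thus $w$ represents $\pm\|F\|$ times the fundamental class of $\tilde B$.
Lemma~\ref{l:count}(b) gives, for almost all $y\in H$,
$$
\|F\|=\Big|\sum_{i,g}\lambda_i\,a(g\rho_i)\chi_{g\tau_i}(y)\Big|
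\leq\sum_i|\lambda_i|\sum_g|\chi_{\tau_i}(g^{-1}y)| \ .
$$
Integrating over a fundamental domain for $\Gamma$ in $H$, and using
Lemma~\ref{l:count}(a), we find
$$
\|F\|\cdot v_p\|B\|\leq\sum_i|\lambda_i|\int_H|\chi_{\tau_i}|
\leq v_p\sum_i|\lambda_i| \ .
$$
Now take the infimum over $z$.
\end{proof}

\begin{cor}\label{c:six}
The inequality~\eqref{l} holds whenever $\dim X\leq 6$.
\end{cor}
\begin{proof}
Either $p\leq 3$ and Theorem~\ref{t:base} applies, or $F$ is a surface
and~\cite{HK} applies, or $F$ is a circle and $\|F\|=0$.
\end{proof}

When the base is a surface, the constant can be improved. As in~\cite{bucher},
the gain comes from the cocycle relations between the faces of a simplex. Put
$k=\lfloor n/3\rfloor+1$ and
$$
\kappa_n=\frac32\sum_{j=1}^k\frac1{j^2}-
\begin{cases}\frac{1}{2k^2}&\text{if $3$ divides $n$,}\\[2pt]
0&\text{otherwise.}\end{cases}
$$
This sequence is non-decreasing and converges to $\frac{\pi^2}4$. Its terms for
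$n=2,\ldots,7$ are
$\frac32,\frac74,\frac{15}8,\frac{15}8,\frac{143}{72},\frac{49}{24}$.

\begin{thm}\label{t:surface}
If $B$ is a surface and $F$ is any manifold of dimension $n\geq 2$, then
$$
\|X\|\geq\kappa_n\,\|F\|\cdot\|B\| \ .
$$
\end{thm}
\begin{proof}
We may assume that $B=\Hy^2/\Gamma$ is hyperbolic. Cut $B$ into pairs of pants,
and each of these into two ideal triangles whose sides spiral towards the
boundary. This gives $2|\chi(B)|=\|B\|$ triangles. In each lift of a triangle,
draw the tripod formed by the rays from the center to the three vertices. These
tripods are pairwise disjoint, and $\Gamma$ permutes them freely with $\|B\|$
orbits.

A tripod $v$ divides $\Hy^2$ into three sectors, which we number
counterclockwise by $l\in\mathbb Z/3$. We assign each point of $v$ to an
adjacent sector, and make these choices equivariantly. For $v\neq v'$, let $S$
be the sector of $v$ containing $v'$, and $S'$ the sector of $v'$ containing
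$v$. The complement of the interior of $S$ is connected, contains $v$ and
misses $v'$. Therefore
\begin{equation}\label{cover}
S\cup S'=\Hy^2 \ .
\end{equation}

Identify the pulled back bundle $\hat X$ with $F\times\Hy^2$, and let $\hat z$
be the lift of a fundamental cycle of $X$, as before. Let $a$ be an alternating
cocycle on $F$ with $\|a\|_\infty\leq1$ and $\langle a,[F]\rangle=\|F\|$. For
$v$ in a fixed set of orbit representatives, let $a_v$ be the pullback of $a$
to $\hat X$. For the other tripods, define $a_v$ by equivariance.

\smallskip
\emph{A family of cocycles.}
Fix $v$. For a simplex $\sigma$ in $\hat X$, let $A_l$ be the set of indices of
the vertices which project to the $l$-th sector. We call $s=(s_1,s_2,s_3)$,
where $s_l=|A_l|$, the \emph{type} of $\sigma$. If $\dim\sigma=n+2$ and $i<j$,
let $b_{ij}$ be $(-1)^{i+j}$ times the value of $a_v$ on the face of $\sigma$
omitting the vertices $i$ and $j$. Put $b_{ji}=-b_{ij}$ and $b_{ii}=0$. The
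cocycle relation on the $i$-th face of $\sigma$ reads $\sum_jb_{ij}=0$. Summing
this over $i\in A_l$ shows that
$$
\Phi_v(\sigma)=\sum_{i\in A_l}\ \sum_{j\in A_{l+1}}b_{ij}
$$
does not depend on $l$. In particular
\begin{equation}\label{flow}
|\Phi_v(\sigma)|\leq s_ls_{l+1}\qquad\text{for all $l$.}
\end{equation}

For any function $\omega$ of the type, the cochain
$c_v(\sigma)=\omega(s)\Phi_v(\sigma)$ is a cocycle. To see this, let
$\dim\sigma=n+3$. For $i<j<m$, let $b_{ijm}$ be $(-1)^{i+j+m}$ times the value
of $a_v$ on the face omitting $i$, $j$ and $m$, and extend antisymmetrically.
The faces $\partial_m\sigma$ with $m\in A_l$ all have the same type, and
$$
\sum_{m\in A_l}(-1)^m\Phi_v(\partial_m\sigma)
=\sum_{i,m\in A_l}\ \sum_{j\in A_{l+1}}b_{ijm}=0
$$
by antisymmetry in $i$ and $m$.

\smallskip
\emph{Their value on the fundamental class.}
Let $v$ be one of the orbit representatives, with center $o$. We claim that
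\begin{equation}\label{value}
\langle c_v,\hat z\rangle=-\|F\|\sum_s\omega(s) \ ,
\end{equation}
where $s$ runs over the triples of positive integers with sum $n+3$, and
$\hat X$ has the product orientation. The complements of the three closed
sectors form an open cover of $\Hy^2\setminus o$. Let $D$ be the subcomplex of
$C_*(\hat X)$ spanned by the simplices which project into a member of this
cover. Then $c_v$ vanishes on $D$ by~\eqref{flow}, and
$$
H_{n+2}(C_*(\hat X)/D)=H_{n+2}(F\times\Hy^2,F\times(\Hy^2\setminus o))
\cong\R \ .
$$
A set of given diameter which meets all three closed sectors stays within
bounded distance of $o$. So all but finitely many terms of $\hat z$ lie in $D$,
and $\hat z$ represents the orientation class in this group. So does
$z_F\times\Delta$, where $z_F$ is a fundamental cycle of $F$, and $\Delta$ is
an equilateral triangle centered at $o$ whose $l$-th vertex is on the bisector
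of the $l$-th sector.

For an $n$-simplex $\rho$ in $F$, the shuffle product $\rho\times\Delta$
contains exactly one simplex of each positive type $s$, and it has sign
$(-1)^{s_2-1}$. Since $a$ is alternating, it vanishes on degenerate simplices.
Hence the only term that can contribute to $\Phi_v$, computed with $l=1$, has
$i=s_1-1$ and $j=s_1+s_2-1$. This term is $(-1)^{s_2}a(\rho)$,
and~\eqref{value} follows.

\smallskip
\emph{The choice of $\omega$.}
Note that $3k\leq n+3<3(k+1)$. Call an index $l$ \emph{critical} for a type $s$
with sum $n+3$ if
$$
s_l\leq k \ ,\qquad s_{l+1}\leq k \ ,\qquad s_l+s_{l+1}>k \ .
$$
Two indices can be critical only if $3$ divides $n$ and $s=(k,k,k)$, and then
all three are. For this type put $\omega(s)=1/k^2$. If $l$ is the only critical
index put $\omega(s)=1/(2s_ls_{l+1})$, and if there is none put $\omega(s)=0$.
We have
$$
\sum_{x,y\leq k<x+y}\frac1{xy}=\sum_{j=1}^k\frac1{j^2} \ .
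$$
Indeed, on passing from $k-1$ to $k$, the left-hand side gains
$\frac1{k^2}+\frac2k\sum_{x<k}\frac1x$ and loses
$\sum_{x<k}\frac1{x(k-x)}=\frac2k\sum_{x<k}\frac1x$. It follows that
$\sum_s\omega(s)=\kappa_n$.

Fix an $(n+2)$-simplex $\sigma$, and call $v$ \emph{active} if the type of
$\sigma$ with respect to $v$ has a critical index. For each active $v$ choose
such an index $l$, and let $K_v=A_l\cup A_{l+1}$, so that $|K_v|>k$. Let
$v\neq v'$ be active, with $S$ and $S'$ as in~\eqref{cover}. Suppose that $S$
is one of the two sectors defining $K_v$. Then at most $k$ vertices lie over
$S$, and so more than $k$ lie over $S'$. Hence $S'$ is not one of the sectors
defining $K_{v'}$. By~\eqref{cover} all of $K_{v'}$ then lies over $S$, which
contradicts $|K_{v'}|>k$.

Thus $K_v$ lies over the complement of $S$, and likewise $K_{v'}$ over the
complement of $S'$. By~\eqref{cover} they are disjoint. As $3(k+1)>n+3$, at
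most two tripods are active. Moreover, if $v$ gives the type $(k,k,k)$ then no
other tripod is active, since $l$ could have been chosen so that $S$ is one of
the sectors defining $K_v$. By~\eqref{flow}, an active tripod has
$|c_v(\sigma)|\leq 1$ if the type is $(k,k,k)$, and
$|c_v(\sigma)|\leq\frac12$ otherwise.

Consequently $\sum_vc_v$ is a $\Gamma$-invariant cocycle of norm at most $1$.
It descends to $X$, and its value on $[X]$ is the sum of
$\langle c_v,\hat z\rangle$ over the $\|B\|$ orbit representatives.
By~\eqref{value} this has absolute value $\kappa_n\|F\|\cdot\|B\|$, and the
theorem follows from~(i).
\end{proof}

\begin{rem}
For $n=2$ we recover Bucher's sharp inequality $\|X\|\geq 6\chi(X)$ for bundles
with hyperbolic fiber and base. For $n\geq 3$ the result is stronger than hers
even when $X=F\times B$. Viewed as a surface bundle over $F$, this product is
covered by~\cite{bucher}, whose method of alternating the cup product with the
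Euler class gives the constant $2-1/\lfloor\frac{n+3}{2}\rfloor$. That is
$\frac53$ for $n=3,4$ and $\frac74$ for $n=5,6$. It is always less than $2$,
whereas $\kappa_n>2$ for $n\geq 7$.
\end{rem}

We now allow an arbitrary base, and extend the theorem of Hoster and Kotschick
to $3$-dimensional fibers. The volume cocycle takes over the role of the Euler
class.

\begin{thm}\label{t:fiber}
Let $F$ be a $3$-manifold with no summand $S^1\times S^2$, and let $M$ be any
one of its prime summands. Then $\|X\|\geq\|M\|\cdot\|B\|$ for every base $B$.
In particular, \eqref{l} holds whenever $F$ is a prime $3$-manifold.
\end{thm}
\begin{proof}
The last statement follows from the first because $\|S^1\times S^2\|=0$. We may
assume that $\|M\|>0$, so that $M$ is aspherical. Let $\Gamma=\pi_1(M)$, and
let $A$ be the group of automorphisms of $\Gamma$ which fix
$[M]\in H_3(\Gamma)$.

Transport of the fibers along loops in $X$ gives an action of $\pi_1(X)$ on
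$\pi_1(F)$. It extends the conjugation action of $\pi_1(F)$, and fixes the
image of $[F]$ in $H_3(\pi_1(F))$. Now $\pi_1(F)$ is the free product of the
fundamental groups of the prime summands, which are freely indecomposable and
not infinite cyclic. By the Kurosh subgroup theorem, the action permutes the
conjugacy classes of these factors. This permutation action factors through
$\pi_1(B)$. Passing to a finite covering of $B$ multiplies $\|X\|$ and $\|B\|$
by the same number, so we may assume that it is trivial. Then the kernel of the
projection $\pi_1(F)\to\Gamma$ is invariant. We obtain a homomorphism
$\pi_1(X)\to A$, which on $\pi_1(F)$ is this projection followed by the
conjugation action $\Gamma\to A$.

Next we extend the action of $\Gamma$ on $H$ to an action of $A$ by
orientation-preserving isometries. If $M$ is hyperbolic, this is Mostow
rigidity, and we put $E=\tilde M=H$. Otherwise $M$ is Haken, and we let $E$ be
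the set of walls which bound chambers. Each $\phi_C$ is constant on walls, and
so is defined on $E$. By Waldhausen's theorem~\cite{waldhausen} and the
uniqueness of the JSJ decomposition, every $\theta\in A$ is realized by a
$\theta$-equivariant orientation-preserving homeomorphism of $\tilde M$ which
permutes the walls and the chambers. A chamber is determined by its stabilizer,
and so is a wall of a given chamber. Hence the induced permutations of the
chambers and of $E$ depend only on $\theta$. By Mostow--Prasad rigidity there
is a unique $\theta$-equivariant isometry $H_C\to H_{\theta C}$, and it
preserves orientation. This defines the action of $A$. Since $\phi_C(e)$ is the
fixed point of the stabilizer of the wall of $C$ facing $e$, we have
$\theta\phi_C(e)=\phi_{\theta C}(\theta e)$.

In either case, taking signed volumes of geodesic simplices,
$$
V(e_0,\ldots,e_3)=\frac1{v_3}\sum_C\vol(\phi_C(e_0),\ldots,\phi_C(e_3))
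$$
is an $A$-invariant cocycle on $E$. By Lemma~\ref{l:count}(a) it is bounded by
$1$. Restricting it to the orbit of some $e\in E$ gives a bounded cocycle on
the group $A$. To evaluate its pullback to $\Gamma$ on $[M]$, take a
fundamental cycle of $M$ with a single vertex, lying under $e$. Let $\lambda_i$
be its coefficients and $\tau_i$ lifts of its simplices. By
Lemma~\ref{l:count}(b) the value is
$$
\frac1{v_3}\sum_i\lambda_i\int_H\chi_{\tau_i}
=\frac1{v_3}\int_{H/\Gamma}\sum_{i,g}\lambda_i\chi_{g\tau_i}
=\frac{\vol(H/\Gamma)}{v_3}=\|M\| \ .
$$

Pulling back by $\pi_1(X)\to A$, we get a cocycle $\alpha$ on $X$ with
$\|\alpha\|_\infty\leq 1$ and $\langle\alpha,[F]\rangle=\|M\|$. We finish as
in~\cite{HK}. Choose a cocycle $\beta$ on $B$ with $\|\beta\|_\infty\leq 1$ and
$\langle\beta,[B]\rangle=\|B\|$. Then $\alpha\cup\pi^*\beta$ has norm at most
$1$, and takes the value $\pm\|M\|\cdot\|B\|$ on $[X]$.
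\end{proof}

The summands $S^1\times S^2$ were excluded for a reason. Sliding one foot of a
$1$-handle around in a manifold can destroy the norm of its fundamental class.
Algebraically, such a slide conjugates a factor of a product to the diagonal.
This device comes from the mitotic groups of Baumslag, Dyer and
Heller~\cite{BDH}, and was applied to bounded cohomology by L\"oh~\cite{loeh}.

For a group $\Gamma$ and $r\geq 1$, let $G$ be the group obtained from
$\Gamma^{r+1}$ by adjoining generators $t_1,\ldots,t_r$ with the relations
$$
t_j\,(1,\gamma_1,\ldots,\gamma_r)\,t_j^{-1}=(\gamma_j,\gamma_1,\ldots,\gamma_r)
\qquad(\gamma_1,\ldots,\gamma_r\in\Gamma) \ .
$$
Let $\iota\colon\Gamma\to G$ be given by $\iota(\gamma)=(\gamma,1,\ldots,1)$.

\begin{lem}\label{l:mitosis}
If $\xi\in H_n(\Gamma)$ and $0<n\leq 2r+1$, then $\|\iota_*\xi\|=0$.
\end{lem}
\begin{proof}
For $S\subset\{0,\ldots,r\}$, let $d_S\colon\Gamma\to\Gamma^{r+1}$ be the
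homomorphism whose $j$-th component is the identity for $j\in S$, and is
trivial otherwise. Let $d$ be the full diagonal, and let $\epsilon$ be the
projection of $H_*(\Gamma)$ to $H_0(\Gamma)$, which is induced by the trivial
endomorphism. By the K\"unneth formula,
$$
\delta=\sum_S(-1)^{r+1-|S|}(d_S)_*\xi=(1-\epsilon)^{\otimes(r+1)}d_*\xi \ .
$$
Thus $\delta$ is a sum of cross products of $r+1$ classes of positive degree.
As $n\leq 2r+1$, each of these products has a factor of degree one. So
$\|\delta\|=0$ by~(iii).

If $j\in S\subset\{1,\ldots,r\}$, then $t_j$ conjugates $d_S$ to
$d_{S\cup\{0\}}$ in $G$. Therefore the terms of $\delta$ indexed by $S$ and by
$S\cup\{0\}$ cancel in $H_n(G)$ for all non-empty $S\subset\{1,\ldots,r\}$. The
term indexed by the empty set is zero. Hence the image of $\delta$ in $H_n(G)$
is $(-1)^r\iota_*\xi$.
\end{proof}

To pass from the fiber to the total space, we use a base whose fundamental
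group is a direct product. One factor produces the monodromy, and the other
carries the simplicial volume.

\begin{thm}\label{t:counter}
Let $M$ and $B_0$ be smooth manifolds of dimensions $n\geq 3$ and $p\geq 4$.
Let $F$ be the connected sum of $M$ with $r\geq\lfloor n/2\rfloor$ copies of
$S^1\times S^{n-1}$. Then there is a smooth oriented bundle $X\to B$ with fiber
$F$ and $\dim B=p$, such that
$$
\|F\|=\|M\| \ ,\qquad\|B\|=\|B_0\| \ ,\qquad\|X\|=0 \ .
$$
\end{thm}
\begin{proof}
The first equality follows from~(iii). Let $\Gamma=\pi_1(M)$ and
$\Lambda=\pi_1(B_0)$. Fix distinct points $y_1,\ldots,y_r\in M$. Let $P$ be the
manifold of $r$-tuples of positively oriented tangent frames at pairwise
distinct points of $M\setminus\{y_1,\ldots,y_r\}$. Since $n\geq 3$, the space
of such tuples of points is connected with fundamental group $\Gamma^r$, and
$\pi_1(GL_n^+(\R))$ is finite. So $P$ is connected, and the footpoints give a
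surjection
$$
(\rho_1,\ldots,\rho_r)\colon\pi_1(P)\longrightarrow\Gamma^r
$$
with finite kernel $Z$. In particular $\pi_1(P)$ is finitely presented.

Consider the inclusion of $\{\text{point}\}\times B_0$ in $P\times B_0$. By
adding summands $S^1\times S^{p-1}$ to its domain we make it surjective on
$\pi_1$. The kernel is then normally generated by finitely many elements, and
as $p\geq 4$ we can kill it by surgery on embedded circles. The result is a
smooth map $f\colon B\to P\times B_0$ which is an isomorphism on $\pi_1$ and is
oriented bordant to the original inclusion. Thus
\begin{equation}\label{bord}
\pi_1(B)=\pi_1(P)\times\Lambda \ ,\qquad f_*[B]=[\text{point}]\times[B_0] \ .
\end{equation}
Since $B_0$ is a retract of $P\times B_0$, we get $\|B\|=\|B_0\|$ from~(ii).

The first component of $f$ provides sections $x_1,\ldots,x_r$ of the trivial
bundle $M\times B\to B$, with framed normal bundles. They are disjoint from
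each other and from the constant sections $y_1,\ldots,y_r$. For each $j$,
attach to $M\times B\times[0,1]$ a fiberwise orientable $1$-handle
$B\times D^n\times D^1$, with feet along $x_j$ and $y_j$ in
$M\times B\times\{1\}$. This gives an oriented bordism $W$ from $M\times B$ to
the total space $X$ of a smooth oriented bundle over $B$ with fiber $F$.

Viewed from the other end, $W$ is obtained from $X\times[0,1]$ by attaching
copies of $B\times D^n\times D^1$ along $B\times S^{n-1}\times D^1$. As
$n\geq 3$, the inclusion $X\to W$ is an isomorphism on $\pi_1$. On the other
hand, $W$ is homotopy equivalent to $M\times B$ with $r$ cylinders
$B\times D^1$ joining $y_j$ to $x_j$. By van Kampen's theorem, $\pi_1(W)$ is
obtained from $\Gamma\times\pi_1(P)\times\Lambda$ by adjoining generators $t_j$
with the relations
$$
t_j\,(1,u,\lambda)\,t_j^{-1}=(\rho_j(u),u,\lambda)
\qquad(u\in\pi_1(P),\ \lambda\in\Lambda) \ .
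$$
The $t_j$ commute with $\Lambda$ and with $Z$. Hence $Z$ is a finite normal
subgroup of $\pi_1(W)$, and the quotient is $G\times\Lambda$, with $G$ as in
Lemma~\ref{l:mitosis}.

By~(ii), $\|X\|$ is the seminorm of the image of $[X]$ in
$H_{n+p}(G\times\Lambda)$. This is also the image of $[M\times B]$, because the
two classes agree in $W$. The map from $M\times B$ to the classifying space of
$G\times\Lambda$ factors, up to homotopy, through $M\times P\times B_0$.
By~\eqref{bord} the image is therefore $\iota_*[M]\times[B_0]$, where we write
$[M]$ and $[B_0]$ also for their images in group homology. It has seminorm zero
by Lemma~\ref{l:mitosis} and~(iii).
\end{proof}

Taking $M$ and $B_0$ to be hyperbolic completes the proof of
Theorem~\ref{t:main}. It also shows that the dimension bound in
Corollary~\ref{c:six} is optimal. For $3$-dimensional fibers, we can now say
exactly when positivity passes to the total space:

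\begin{cor}
Let $F$ be a $3$-manifold with $\|F\|>0$. All oriented $F$-bundles over bases
with $\|B\|>0$ have $\|X\|>0$ if and only if $F$ has no summand
$S^1\times S^2$.
\end{cor}
\begin{proof}
By~(iii), some prime summand of $F$ has positive simplicial volume. If there is
no summand $S^1\times S^2$, apply Theorem~\ref{t:fiber}. If there is one, apply
Theorem~\ref{t:counter} with $n=3$ and $r=1$.
\end{proof}

In Theorem~\ref{t:fiber}, one cannot replace $\|M\|$ by any fixed positive
multiple of $\|F\|$:

\begin{ex}
Let $M$ be a hyperbolic $3$-manifold, and construct $B$, $x_1$ and $y_1$ as
above, with $r=1$ and $\|B_0\|>0$. Take $m$ copies of $M\times B$, and join the
section $x_1$ of each copy except the last to the section $y_1$ of the next by
a fiberwise $1$-handle. We obtain a bundle $X$ whose fiber $F$ is the connected
sum of $m$ copies of $M$. The role of $G$ is now played by the amalgam of $m$
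copies of $\Gamma\times\Gamma$, in which the diagonal of each copy is
identified with the subgroup $1\times\Gamma$ of the next.

In the homology of this group, let $\mu_j$, $\nu_j$ and $\nu_{j+1}$ be the
images of $[M]$ in the first factor, the second factor and the diagonal of the
$j$-th copy. As in Lemma~\ref{l:mitosis}, $\nu_{j+1}-\nu_j-\mu_j$ has seminorm
zero. Hence $\|\sum_j\mu_j\|=\|\nu_{m+1}-\nu_1\|\leq 2\|M\|$, and the proof of
Theorem~\ref{t:counter} gives
$$
\|X\|=\Big\|\sum_j\mu_j\times[B_0]\Big\|
\leq\frac2m\binom{p+3}{3}\|F\|\cdot\|B\| \ .
$$
\end{ex}

The fibers in our counterexamples are not aspherical, and we do not know
whether~\eqref{l} can fail when both fiber and base are. Nor do we know whether
the constants $\kappa_n$ are optimal for $n\geq 3$, or whether they also hold
for non-trivial surface bundles over $n$-dimensional bases.

\end{document}
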